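# A Nearly Optimal Derandomization of Online Covering and Network Design

Claude

*Autonomous unpublished manuscript*

## Abstract

In an online covering problem, there is a known set of items with costs and a known set of $N$ potential requests, each an arbitrary monotone condition on the purchased items. Up to $k$ requests arrive one by one, and each must be satisfied on arrival. This model includes non-metric facility location and the standard online network design problems.

We determine, up to logarithmic factors, how much randomization can help in this model. Every $c$-competitive randomized algorithm can be turned into a deterministic one with ratio $O(c\cdot\min\{\sqrt{k\log N},\,(N\log N)^{1/3}\})$. Both exponents are optimal, already for the group Steiner problem on (exponentially large) trees. There is also a covering problem with $\mathrm{poly}(k)$ items and requests whose randomized ratio is $O(1)$ and whose deterministic ratio is $\Omega(\sqrt k)$. For algorithms with $\log_2 s$ random bits, the optimal loss is $\min\{\sqrt{k/s},\,(N/s)^{1/3}\}$, again up to logarithmic factors.

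We also give a deterministic polynomial-time $\tilde O(\sqrt k)$-competitive algorithm for online group Steiner tree. Finally, we show that polylogarithmic deterministic ratios, which are attainable for non-metric facility location, are impossible for multicast in trees of depth two.

## 1 Introduction

Many online network design algorithms maintain a fractional solution and round it with random bits hidden from the adversary. For set cover and non-metric facility location, the rounding can be made deterministic at a logarithmic cost [1, 7]. This paper determines the cost of derandomization when purchases may depend on each other in arbitrary ways.

**Instances and Objectives.** A *covering system* consists of a finite set of items with non-negative costs and a set of $N\ge2$ potential requests. Each request specifies which sets of items *satisfy* it. We require only that some set does, and that supersets of satisfying sets are satisfying. An *input* $\sigma$ is a sequence of distinct requests, and $\mathrm{OPT}(\sigma)$ is the minimum cost of a set that satisfies all of them.

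In the *group Steiner tree* (GST) problem, the items are the edges of a rooted graph. A request is a group of nodes, one of which must be connected to the root. We consider two special cases.

- In *two-level facility location*, each lower facility can be opened only together with its parent upper facility. A client needs an open lower facility from its list.
- In *multicast* [2], there is a family of rooted trees. A client occupies at most one node in each tree and must be connected to one of the roots.

**Online Scenario.** The algorithm knows the covering system and receives the input one request at a time. It must satisfy each request on arrival, and it never discards an item. It is *$c$-competitive* if its expected cost is at most $c\cdot\mathrm{OPT}(\sigma)$ for every fixed input $\sigma$. It is $c$-competitive *for horizon $k$* if this holds whenever $|\sigma|\le k$. Running time is unrestricted unless stated otherwise.

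An *$s$-mixture* runs one of $s$ deterministic algorithms, chosen uniformly at the start. For $s$ a power of two, these are exactly the algorithms with $\log_2s$ random bits.

### 1.1 Related Work

Randomized algorithms with polylogarithmic ratios are known for non-metric facility location, multicast and GST [2], for group Steiner forest [18], and for directed Steiner tree [9, Corollary 22]. Hoppenworth et al. [15] used Reed–Muller codes to prove a lower bound of $\exp(\Omega(\sqrt{\log n}))$ for directed Steiner network. Their bound applies to randomized algorithms as well, so it does not separate the two kinds.

Ben-David et al. [5] showed how to derandomize algorithms that are competitive against adaptive adversaries. Randomization can also be replaced by a short advice string, which however depends on the future input; see [17]. Cosson and Massoulié [11] studied how many random bits are needed for metrical task systems.

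### 1.2 Previous Work on Deterministic Online Network Design

Alon et al. [1] gave a deterministic polylogarithmic algorithm for set cover. Deterministic algorithms for network design were posed as an open problem in [2, 8].

The starting point of this paper is the work of Bienkowski, Feldkord and Schmidt [7], who obtained a nearly optimal deterministic ratio for non-metric facility location. They asked for a deterministic rounding method that copes with dependencies between purchases. They also suggested that their approach should extend to multicast and GST on trees.

Haeupler, Hershkowitz and Zuzic [14] reduced deterministic GST on graphs to trees, and obtained a ratio that is linear in the maximum group size. For groups of arbitrary size, we know of only two earlier bounds in terms of $k$ and $N$. Serving each request separately gives ratio $k$. Universal set cover [16], applied to the family of all subtrees, gives $O(\sqrt{N\log N})$.

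### 1.3 Our Results

**Theorem 1.** *Let $1\le s\le k\le N$. If a covering system has a $c$-competitive randomized algorithm for horizon $k$, then it has an $s$-mixture whose ratio for horizon $k$ is*
$$O\left(c\cdot\left(\log N+\min\left\{\sqrt{\frac{k\log N}{s}},\ \left(\frac{N\log N}{s}\right)^{1/3}\right\}\right)\right).$$

For $s=1$ the additive $\log N$ can be dropped, because ratio $k$ is always attainable. Together with [2, 9, 18], this gives deterministic $\tilde O(\min\{\sqrt k,N^{1/3}\})$-competitive algorithms for GST, group Steiner forest and directed Steiner tree. Here $\tilde O$ hides factors polylogarithmic in $N$ and in the size of the graph.

Both terms of the minimum are optimal up to logarithmic factors.

**Theorem 2.** *Let $s\ge1$ and let $L$ be sufficiently large. For each item below, there is a covering system on which every $s$-mixture has ratio $\Omega(L)$ for horizon $k$.*

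- *(a) GST on a tree, with $k=6sL^2$, $N=k^2$, and randomized ratio $O(1)$.*
- *(b) GST on a tree, with $k\le N=O(sL^3\log^2(sL))$, and randomized ratio $O(\log N)$.*
- *(c) For $s=1$: two-level facility location, with $k=6L^3$, $N=k^2$, and randomized ratio $O(1)$.*
- *(d) For $s=1$: a system with $\mathrm{poly}(k)$ items, $k=6L^2$, $N=k^2$, and randomized ratio $O(1)$.*

*The randomized ratios hold for all inputs, of any length.*

Part (c) shows that one additional level of facilities raises the cost of derandomization from logarithmic to polynomial in the number of clients. Our last two results concern explicitly given graphs.

**Theorem 3.** *Online GST on $n$-node graphs with $N$ potential groups has a deterministic polynomial-time algorithm with ratio $O(\sqrt{k\log N}\cdot\log^{5/2}n)$.*

**Theorem 4.** *For infinitely many $n$, there is a multicast system with trees of depth two and at most $n$ nodes and clients, on which every deterministic algorithm has ratio $(\log n)^{\Omega(\log\log n/\log\log\log n)}$.*

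Thus the polylogarithmic guarantee of [7] does not extend to multicast.

**Challenges.** It is easy to find $O(\log N)$ random strings that handle any single next request. However, an adversary who knows these strings can steer the algorithm into a state where all of them are bad. Each replacement may cost as much as a whole solution.

For the lower bound, the difficulty is to keep the system easy for a randomized algorithm. That algorithm must compete on all inputs, including those that mix many of the adversary's strategies in an arbitrary order.

**Our Techniques.** For Theorem 1, we let a request change the simulated algorithm's state only if its expected marginal cost is large. Few requests qualify, and each carries only $\log N$ bits. This limits the number of random strings that the adversary can spoil. The argument borrows from Newman's reduction of randomness [19], the split into easy and hard queries in private data analysis [20], and sketch switching in robust streaming [6].

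For Theorem 2, the adversary writes the algorithm's past choices along a path in a tree, and the requests form a random tree code [21] of this path. One expansion property of the code makes other paths useless to the deterministic algorithm. A second one lets a randomized algorithm decode any input into a small subtree.

**Note about the Size of the Systems.** The trees in Theorem 2 have exponential size. Part (d) has few items, but its requests are defined through such a tree. Theorem 2 therefore settles the cost of a general derandomization. It does not settle the deterministic ratio of GST on graphs of polynomial size.

### 1.4 Preliminaries and Paper Organization

We use two standard estimates. If $Z$ is a sum of independent $0/1$ variables with $\mathbf E[Z]\le\mu$, then for every integer $z\ge1$,
$$\Pr[Z\ge z]\le \mu^z/z!\le(e\mu/z)^z. \tag{1}$$
A rooted tree with at most $\Delta$ children per node has at most $(4\Delta)^m$ subtrees that contain the root and have $m$ edges. This follows by encoding a depth-first traversal.

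**Paper Overview.** Section 2 proves Theorem 1, and Section 3 proves Theorem 2. Sections 4 and 5 prove Theorems 3 and 4.

## 2 General Derandomization

Fix a randomized algorithm $A$ that is $c$-competitive for horizon $k$. We first assume that a budget $B>0$ with $\mathrm{OPT}(\sigma)\le B$ is known. Section 2.3 removes this assumption.

### 2.1 Seeds and Bundles

An input $\pi$ is *admissible* if $|\pi|\le k$ and $\mathrm{OPT}(\pi)\le B$. Every subsequence of an admissible input is admissible.

A *seed* $\omega$ fixes all random choices of $A$. Let $A_\omega(\pi)$ be the set that $A$ owns after serving $\pi$ with seed $\omega$. When the concatenation $\pi r$ is admissible, define
$$\delta(\pi,r)=\mathbf E_\omega\big[\mathrm{cost}(A_\omega(\pi r)\setminus A_\omega(\pi))\big].$$
We say that $\omega$ *fits* $(\pi,r)$ if
$$\mathrm{cost}(A_\omega(\pi))\le3cB\qquad\text{and}\qquad \mathrm{cost}(A_\omega(\pi r)\setminus A_\omega(\pi))\le3\,\delta(\pi,r).$$
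By Markov's inequality, a random seed fits with probability at least $1/3$.

A *bundle* is a list of $m=\lceil\log_{3/2}(8N^5)\rceil$ seeds. It *fails on $\pi$* if there are a prefix $\pi'$ of $\pi$ (possibly $\pi$ itself) and a request $r$ such that $\pi'r$ is admissible and no seed of the bundle fits $(\pi',r)$. A bundle that fails on $\pi$ also fails on every extension of $\pi$.

**Lemma 5.** *There is a collection of $s(k+1)$ bundles such that, for every admissible $\pi$, at most $|\pi|$ of them fail on $\pi$.*

*Proof.* Choose all seeds independently, and fix an admissible $\pi$ of length $j$. There are at most $N^2$ relevant pairs $(\pi',r)$, so each bundle fails with probability at most $N^2(2/3)^m$. There are at most $2N^2$ bundles. Hence the probability that at least $j+1$ of them fail is at most
$$\big(2N^4(2/3)^m\big)^{j+1}\le(4N)^{-(j+1)}.$$
There are at most $N^j$ inputs of length $j$, and $\sum_{j\ge0}N^j(4N)^{-(j+1)}<1$. ∎

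### 2.2 Algorithm DET

Split the bundles of Lemma 5 into $s$ lists of length $k+1$, and let $\tau=cB\sqrt{m/(sk)}$. For $j\in[s]$, algorithm $\mathrm{DET}_j$ keeps a subsequence $\pi$ of the input, initially empty. It serves a request $r$ as follows.

1. Take the first bundle in list $j$ that does not fail on $\pi$.
2. Take a seed $\omega$ of this bundle that fits $(\pi,r)$, and buy $A_\omega(\pi r)$.
3. If $\delta(\pi,r)>\tau$, append $r$ to $\pi$.

The bundle in Step 1 exists because at most $k$ bundles fail. The set bought in Step 2 satisfies $r$. The sequence $\pi$ does not depend on $j$.

**Lemma 6.** *On every admissible input, the average cost of $\mathrm{DET}_1,\dots,\mathrm{DET}_s$ is $O\big(cB(\log N+\sqrt{k\log N/s})\big)$.*

*Proof.* Let $\pi^*$ be the final value of $\pi$. The values $\delta(\pi,r)$ of the appended requests sum to $\mathbf E[\mathrm{cost}(A_\omega(\pi^*))]\le cB$. Therefore $|\pi^*|\le cB/\tau$, and the values $\delta(\pi,r)$ of all requests sum to at most $cB+k\tau$.

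Split each purchase into its *base* $A_\omega(\pi)$ and its *increment* $A_\omega(\pi r)\setminus A_\omega(\pi)$. The increments cost at most $3(cB+k\tau)$ in total.

The bases bought with a fixed seed are nested, so together they cost at most $3cB$. If $f_j$ bundles of list $j$ fail on $\pi^*$, then $\mathrm{DET}_j$ uses at most $m(1+f_j)$ seeds. By Lemma 5, $\sum_jf_j\le|\pi^*|\le cB/\tau$. The average cost is thus at most
$$3(cB+k\tau)+3cBm\left(1+\frac{cB}{s\tau}\right)=cB\left(3+3m+6\sqrt{km/s}\right).\qquad∎$$

### 2.3 Handling Long Inputs and an Unknown Optimum

*Proof of Theorem 1.* Let $\kappa=\lceil(N^2s/\log N)^{1/3}\rceil$. Then
$$\sqrt{\kappa\log N/s}=\Theta\big((N\log N/s)^{1/3}\big)\qquad\text{and}\qquad N/\kappa\le(N\log N/s)^{1/3}.$$
If $k\le\kappa$, we apply Lemma 6 directly.

Otherwise, we add a preprocessing step. While some set of cost at most $B$ satisfies at least $\kappa$ unmarked potential requests, we buy it and mark these requests. This costs at most $(N/\kappa)B$. Afterwards, an input with optimum at most $B$ contains fewer than $\kappa$ unmarked requests, because its optimal solution satisfies all of them. We serve these requests by Lemma 6 with horizon $\kappa$. (Lemmas 5 and 6 need only that $s$ and the horizon are at most $N$.)

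In both cases the average cost is $O(\rho B)$, where $\rho$ is the ratio claimed in the theorem.

To remove the assumption on $B$, we buy all zero-cost items and start with $B=0$. Whenever the optimum of the requests seen so far exceeds $B$, we set $B$ to twice this optimum and restart from the current request, keeping the same index $j$. The requests of each phase are admissible for its budget. The budgets sum to at most $4\,\mathrm{OPT}(\sigma)$. ∎

## 3 Lower Bound

### 3.1 The Construction

The construction has a *deep* and a *flat* version. Its parameters are integers $L$ (sufficiently large), $w\ge1$ and $b$, where $2\le b\le wL$. Let
$$K=wL,\qquad M=2KL,\qquad \gamma=\lceil6\log_bK\rceil,\qquad \lambda=\gamma K,\qquad q=b\gamma L.$$
Note that $\gamma\ge6$ and $b^\gamma\ge K^6$.

**Requests.** The potential requests are the triples $(t,i,y)\in[L]\times[\lambda]\times[q]$. We call $t$ the *round* of the request. We have $N=b\gamma^2KL^2\le K^5$.

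**Label Tree.** We define an auxiliary rooted tree. Each of its non-root nodes has a round in $[L]$ and a label in $[M]^w$.

- In the deep version, the root has one child of round $1$ for every label. Each node of round $t<L$ has one child of round $t+1$ for every label.
- In the flat version, the root has one child for every pair of a round and a label, and there are no other nodes.

A node *forbids* $v\in[M]$ if $v$ occurs in its label or in the label of an ancestor. A set of non-root nodes is *closed* if it contains all non-root ancestors of its members. A *track* is a closed set with exactly one node of each round. There are $M^K$ tracks.

Each node $a$ of round $t$ gets a function $f_a:[\lambda]\to[q]$, chosen in Lemma 7. The node *covers* the requests
$$X(a)=\{(t,i,f_a(i)):i\in[\lambda]\}.$$

**The Network.** The GST system is a tree whose root is incident to three kinds of edges.

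- For each request, there is a pendant *private edge* of cost $1$.
- For each round, there is a pendant *round edge* of cost $K$.
- For each $v\in[M]$, there is a *gate* of cost $K$. It leads to the root of a copy of the label tree from which all nodes that forbid $v$ have been removed. The edges of this copy are *label edges*, and each costs $w$.

The group of a request $r$ contains the end of its private edge, the end of its round edge, and all copies of nodes that cover $r$. The flat version is a two-level facility location system: a pendant edge is an upper facility with one free lower facility.

### 3.2 Structural Properties

For a set $P$ of requests and a set $H$ of non-root nodes, let
$$I(P,H)=\sum_{a\in H}|P\cap X(a)|.$$
For a track $T$, let $X(T)=\bigcup_{a\in T}X(a)$.

**Lemma 7.** *The functions $f_a$ can be chosen so that every closed set $H$ has the following properties.*

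- *(i) $I(P,H)\le\gamma(w|H|+|P|)$ for every $P$ with at most $\lambda$ requests of each round.*
- *(ii) $I(X(T),H\setminus T)\le\gamma(w|H|+K)$ for every track $T$.*

*Proof.* Choose all values $f_a(i)$ independently and uniformly. Fix a set $P$ with at most $\lambda$ requests of each round, and a set $D$ of at most $m$ nodes. Then $I(P,D)$ is a sum of independent $0/1$ variables with mean at most $m\lambda/q=wm/b$. By (1), for all integers $m,p\ge1$,
$$\Pr[I(P,D)\ge\gamma(wm+p)]\le b^{-\gamma(wm+p)}\le K^{-6(wm+p)}. \tag{2}$$
The number of closed sets of size $m$ is at most $(4LM^w)^m\le K^{5wm}$.

For (i), we may assume that $H$ and $P$ are non-empty. There are at most $K^{5p}$ sets $P$ of size $p$. By (2), property (i) fails with probability at most
$$\sum_{m,p\ge1}K^{-(wm+p)}<1/2.$$

For (ii), fix $T$ and condition on the functions $f_a$ with $a\in T$. This fixes $X(T)$, which has $\lambda$ requests of each round, and leaves the other functions independent. We apply (2) with $D=H\setminus T$ and $p=K$. There are $M^K\le K^{5K}$ tracks, so property (ii) fails with probability at most $\sum_{m\ge1}K^{-(wm+K)}<1/2$. ∎

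From now on the functions $f_a$ are fixed and known to all algorithms.

### 3.3 Deterministic Algorithms

**Lemma 8.** *Fix $w$ deterministic algorithms in the deep version, or one deterministic algorithm in the flat version with $w=L$. There is an input of length $\lambda L$ and optimum at most $2K$ on which each of these algorithms pays at least $K(L-2)$.*

*Proof.* We build a track $T=\{a_1,\dots,a_L\}$. In round $t$, we choose $a_t$ and issue all requests of $X(a_t)$. The nodes of $T$ forbid at most $wL<M$ gates in total. Any other gate, together with the copy of $T$ below it, is a solution of cost $K+wL=2K$.

Call round $t$ *open* for an algorithm if, at the end of that round, it owns a gate that $a_t$ does not forbid. We choose the track so that few rounds are open.

*Deep version.* The node $a_t$ is a child of $a_{t-1}$, where $a_0$ is the root. The $j$-th entry of its label is a gate that algorithm $j$ owns and $a_{t-1}$ does not forbid. If there is no such gate, the entry is $1$. Every open round $t<L$ causes one more of the algorithm's gates to become forbidden. So an algorithm that buys $g$ gates has at most $g+1$ open rounds.

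*Flat version.* The label of $a_t$ lists all gates owned before round $t$, padded with ones. If there are more than $L$ such gates, the algorithm has already paid more than $KL$, and we finish the track arbitrarily. Otherwise, a round is open only if a gate is bought during it. So at most $g$ rounds are open.

Now fix one of the algorithms. Suppose it buys $g$ gates, $d$ round edges and $p$ private edges. Let $H$ be the closed set of nodes that have a copy connected to the root in its final solution. Its cost is at least $Kg+Kd+p+w|H|$.

At least $L-g-1-d$ rounds are not open and have an unbought round edge. At the end of such a round $t$, no owned gate has a copy of $a_t$ below it. Every request of $X(a_t)$ is therefore served by its private edge or covered by a node of $H\setminus T$. By Lemma 7(ii),
$$\gamma K(L-g-1-d)\le p+I(X(T),H\setminus T)\le p+\gamma(w|H|+K).$$
Dividing by $\gamma$ and rearranging gives $Kg+Kd+p+w|H|\ge K(L-2)$. ∎

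### 3.4 Algorithm RAND

Algorithm RAND works in both versions. It serves the first $K$ requests by private edges. After that, it maintains a set $P$ of requests and a closed set $H$, both initially empty. It also draws gates $v_1,v_2,\dots$ independently and uniformly.

When a request $r$ of round $t$ arrives, RAND does nothing if it owns round edge $t$ or if a node of $H$ covers $r$. Otherwise, it performs the following steps.

1. Buy the private edge of $r$, and add $r$ to $P$.
2. If $P$ now contains $K$ requests of round $t$, buy round edge $t$.
3. While there is a non-empty set $D$, disjoint from $H$, such that $H\cup D$ is closed and $I(P,D)\ge2\gamma w|D|$, add $D$ to $H$.
4. Take the first gate $v_j$ that no node of $H$ forbids. Buy it, together with the copy of $H$ below it.

The sets $P$ and $H$ do not depend on the random choices. Step 4 keeps a copy of every node of $H$ connected to the root, so the solution is feasible. The next lemma shows that this step is well defined.

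**Lemma 9.** *At all times, the nodes of $H$ forbid at most $w|H|\le|P|\le M/2$ gates in total.*

*Proof.* By Step 2, $P$ has at most $K\le\lambda$ requests of each round, so $|P|\le KL=M/2$. Since $P$ only grows, Step 3 and Lemma 7(i) give
$$2\gamma w|H|\le I(P,H)\le\gamma(w|H|+|P|).$$
Hence $w|H|\le|P|$. As $H$ is closed, every gate forbidden by one of its nodes occurs in one of its $|H|$ labels. ∎

**Lemma 10.** *At the end of any input $\sigma$, we have $|P|\le2\gamma\cdot\mathrm{OPT}(\sigma)$.*

*Proof.* Fix an optimal solution. The number of requests of $P$ that it serves by private edges or round edges is at most the cost of those edges.

Let $H^*$ be the closed set of nodes that have a copy in the optimal solution. Its label edges cost at least $w|H^*|$. Assign each remaining request $r\in P$ to a node of $H^*$ that covers it. This node was not in $H$ when $r$ arrived. It suffices to show that at most $2\gamma w|H^*|$ requests are assigned.

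Partition $H^*$ according to the request during which a node enters $H$. The nodes that never enter form one more class.

Consider the class $D$ that enters during a request $r_0$. Let $P_0$ and $H_0$ be the values of $P$ and $H$ just before $r_0$ arrives. Every non-root ancestor of a node in $D$ belongs to $H^*$ and enters $H$ no later than that node. Hence $H_0\cup D$ is closed. Step 3 was not applicable to $P_0$ and $H_0$, so
$$I(P_0,D)<2\gamma w|D|.$$
All requests assigned to $D$ lie in $P_0\cup\{r_0\}$. Their number is therefore at most $I(P_0,D)+1\le2\gamma w|D|$.

For the class that never enters, the same argument applies with the final values of $P$ and $H$. Summing over the classes completes the proof. ∎

**Lemma 11.** *RAND is $(3+8\gamma)$-competitive.*

*Proof.* Every solution contains either an edge of cost $K$ or the private edges of all issued requests. So RAND is optimal if $|\sigma|\le K$, and otherwise $\mathrm{OPT}(\sigma)\ge K$.

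Consider the second case, with the final values of $P$ and $H$. Steps 1 and 2 each cost at most $|P|$ in total. By Lemma 9, each $v_j$ is forbidden by the final $H$ with probability at most $1/2$, independently of the others. Step 4 thus uses at most two gates in expectation, and spends at most $K+w|H|\le K+|P|$ on each. By Lemma 10, the expected cost is at most
$$K+2|P|+2(K+|P|)=3K+4|P|\le(3+8\gamma)\cdot\mathrm{OPT}(\sigma).\qquad∎$$

### 3.5 Choosing the Parameters

*Proof of Theorem 2.* Lemma 8 gives ratio at least $L/2-1$ for horizon $k=\gamma wL^2$. Lemma 11 gives randomized ratio $O(\gamma)$. Parts (a)–(c) follow from these choices:

| Part | Version | $w$ | $b$ | $\gamma$ | $N$ |
|---|---|---|---|---|---|
| (a) | deep | $s$ | $K$ | $6$ | $k^2$ |
| (b) | deep | $s$ | $2$ | $O(\log(sL))$ | $2\gamma^2sL^3$ |
| (c) | flat | $L$ | $K$ | $6$ | $k^2$ |

For (d), take the tree from (a) with $s=1$, so that $K=L$ and $M=2L^2$. Give every label edge an independent uniform *token* from a pool of size $L^{11}$.

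We claim that the tokens can be fixed so that every root-connected subtree with $m$ label edges, where $1\le m\le2L^2+1$, carries more than $m/2$ distinct tokens. These edges and their gates form a subtree with at most $2m$ edges in an $M$-ary tree, so there are at most $(8M)^{2m}$ choices. For each choice, the probability that at least $m/2$ edges repeat an earlier token is at most $2^m(m/L^{11})^{m/2}$. The product of these two bounds is $(O(L^{-1/2}))^m$. Summing over $m$ proves the claim.

The items of the new system are the gates, the round edges, the private edges, and the tokens, with each token costing $1$. For a set $S$ of items, let $U(S)$ be the root component formed by the edges that belong to $S$ or carry a token from $S$. We say that $S$ satisfies a request if $U(S)$ does.

Every tree solution yields a solution of the new system of no greater cost. Conversely, suppose that $\mathrm{cost}(S)\le L^2$. Then $U(S)$ has at most $2L^2$ label edges, since a subtree with $2L^2+1$ of them would carry more than $L^2$ tokens. The claim now gives $\mathrm{cost}(U(S))\le2\,\mathrm{cost}(S)$.

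The round edges form a solution of cost $L^2$, so the optima of the two systems differ by a factor of at most two. Thus RAND remains $O(1)$-competitive. A deterministic algorithm for the new system induces one for the tree through $U$. On the input of Lemma 8 it therefore pays at least $L(L-2)/2$, while the optimum is at most $2L$. ∎

## 4 Application to Online Group Steiner Tree

For GST, a fractional solution can replace the expectations of Section 2. We use three known results.

A rooted tree is *well separated* if its costs are positive and each edge costs at most half as much as its parent edge. A vector $x$ of edge capacities *serves* a group if it supports a unit flow from the root to that group.

1. **Embedding [14].** Every rooted $n$-node graph can be mapped, deterministically and in polynomial time, to a well-separated tree of polynomial size whose nodes are copies of graph nodes. Replacing each group by its copies increases the optimum by a factor of $O(\log n)$. Tree solutions map back monotonically and at no greater cost.
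2. **Fractional solution [2, 8].** A deterministic polynomial-time online algorithm maintains a non-decreasing vector $x$ that serves all groups passed to it. Its cost is $O(\log n)$ times their optimum.
3. **Offline rounding [10].** If $x$ serves each of at most $N$ groups on a tree, then a subtree connecting all of them can be found deterministically in polynomial time. Its cost is at most $\beta\cdot\mathrm{cost}(x)$, where $\beta=O(\log n\log N)$.

*Proof of Theorem 3.* At the loss of a factor $O(\log n)$, we work on a well-separated tree. We may assume that $k$ is known, since restarting with a doubled guess loses only a constant factor. For $k\le\beta$, buying shortest paths suffices. Otherwise, let $\theta=\sqrt{\beta/k}$.

The algorithm maintains a vector $x$, initially zero, and the threshold $\tau=\theta\cdot\mathrm{cost}(x)$. For a potential group $g$, let $g^\tau$ be the set of nodes from which $g$ can be reached by a downward path, possibly empty, whose edges each cost at most $\tau$. Such a path costs at most $2\tau$. We call $g$ *ready* if $g^\tau$ contains the root or $2x$ serves $g^\tau$.

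When a group $g$ arrives, we perform two steps.

1. If $g$ is not ready, pass it to the fractional algorithm and update $\tau$. Then buy the offline rounding of $2x$ for the sets $h^\tau$ of all ready potential groups $h$.
2. Now $g$ is ready, so some node of $g^\tau$ is connected to the root. Buy a path of cost at most $2\tau$ from that node to $g$.

We claim that each update in Step 1 raises $\mathrm{cost}(x)$ by at least $\tau/2$, where $\tau$ is the threshold before the update. Since $g$ is not ready, there is an inclusion-minimal cut $C$ between the root and $g^\tau$ with $x(C)<1/2$. Each edge of $C$ lies on the path from the root to a topmost node $u$ of $g^\tau$. The edge directly above $u$ costs more than $\tau$, and hence so do all higher edges. After the update we have $x(C)\ge1$, which proves the claim.

Each update therefore multiplies $\mathrm{cost}(x)$ by at least $1+\theta/2$. Let $\Phi=O(\log n)\cdot\mathrm{OPT}$ be the final value of $\mathrm{cost}(x)$, with OPT measured on the tree. The total cost is at most
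$$2\beta(1+2/\theta)\Phi+2k\theta\Phi=O(\sqrt{\beta k})\cdot\Phi.$$
Including the embedding, the ratio is $O(\sqrt{\beta k}\cdot\log^2n)$. Every step takes polynomial time. ∎

## 5 Lower Bound for Online Multicast

In Section 3, a single node described many earlier choices of the algorithm, which made the tree large. Here we spread this description over many clients.

A *pairing code with $M$ directions* consists of:

- finite sets $Z$ and $Y$;
- a function $F_S:Z\to Y$ for every $S\subseteq[M]$;
- a map $\varphi_i$ with domain $Z\times Y$ for every $i\in[M]$.

On the graph $\Gamma_S=\{(z,F_S(z)):z\in Z\}$, the map $\varphi_i$ must be injective if $i\in S$ and two-to-one if $i\notin S$.

**Lemma 12.** *A pairing code with $M\ge2$ directions yields a multicast system of depth two, with $(|Z||Y|)^{O(\log M)}$ nodes and clients, on which every deterministic algorithm has ratio at least $M/2$.*

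*Proof.* Let $h=\lceil\log_2M\rceil$. The clients are the elements of $[M]\times(Z\times Y)^h$. Tree $i\in[M]$ has a single root edge of cost $1$, followed by leaf edges of cost $|Z|^{-h}$ each. In tree $i$, client $(t,c_1,\dots,c_h)$ occupies the leaf named $(t,\varphi_i(c_1),\dots,\varphi_i(c_h))$.

In round $t=1,\dots,M$, let $S_t$ be the set of root edges that the algorithm owns. If $S_t=[M]$, the input ends. Otherwise, we request all $|Z|^h$ clients in $\{t\}\times(\Gamma_{S_t})^h$.

In each tree of $S_t$, these clients occupy distinct leaves. So the algorithm either buys a new root edge in this round, or spends at least $1$ on leaves of round $t$. Whether or not the input ends early, it pays at least $M$.

Let $t$ be the last round played, and take $i\notin S_t$. Then $i$ lies in none of the earlier sets either. In tree $i$, the clients of each round occupy only $(|Z|/2)^h$ leaves. Hence the optimum is at most $1+M2^{-h}\le2$. ∎

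The code below is a version of the two-server private information retrieval scheme of Dvir and Gopi [12]; see also [3].

*Proof of Theorem 4.* We use the matching vector families of Grolmusz [13], in the form stated in [12]. For every sufficiently large $D$, there are $M=\exp(\Theta(\log^2D/\log\log D))$ pairs $u_i,v_i\in\mathbb Z_6^D$ such that
$$\langle u_i,v_i\rangle=0\qquad\text{and}\qquad\langle u_i,v_j\rangle\in\{1,3,4\}\ \text{ for } i\ne j.$$
We may assume that $u_i\not\equiv0\pmod2$, by appending a coordinate that is $1$ in every $u_i$ and $0$ in every $v_j$.

Let $Z=\mathbb Z_2^D$ and $Y=\mathbb Z_3\times\mathbb Z_3^D$. Below, exponents and positions are taken modulo $2$, and all other values modulo $3$. Define
$$F_S(z)=\sum_{j\in S}(-1)^{\langle z,v_j\rangle}(1,v_j)\qquad\text{and}\qquad \ell_i(y_0,y')=y_0-\langle u_i,y'\rangle.$$
Then
$$\ell_i(F_S(z))+\ell_i(F_S(z+u_i))=\sum_{j\in S}(-1)^{\langle z,v_j\rangle}\big(1+(-1)^{\langle u_i,v_j\rangle}\big)\big(1-\langle u_i,v_j\rangle\big). \tag{3}$$
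The middle factor vanishes when $\langle u_i,v_j\rangle\in\{1,3\}$, and the last factor vanishes when $\langle u_i,v_j\rangle=4$. The term with $j=i$ equals $\pm2$. So (3) is zero exactly when $i\notin S$.

Let $\varphi_i(z,y)$ be the unordered pair $\{(z,\ell_i(y)),\,(z+u_i,-\ell_i(y))\}$. Two distinct points of $\Gamma_S$ have the same image exactly when their positions differ by $u_i$ and (3) is zero. This is therefore a pairing code.

Lemma 12 gives a system with $2^{O(D\log M)}$ nodes and clients, which is at most $n=2^{D^2}$ for large $D$. Its deterministic ratio is at least $M/2=(\log n)^{\Omega(\log\log n/\log\log\log n)}$. ∎

## 6 Final Remarks

We have shown that derandomizing an online covering algorithm costs a factor of $\sqrt k$ in terms of the input length and $N^{1/3}$ in terms of the number of potential requests, up to logarithmic factors. Any better method must use properties of the particular problem.

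The main remaining question concerns graphs of polynomial size, where Theorems 3 and 4 leave a wide gap. Smaller pairing codes would improve the lower bound through Lemma 12, and the recent two-server retrieval scheme of [4] is a natural source for them. We also do not know whether the exponent $1/3$ in Theorem 2(c) is optimal for two-level facility location.
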